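\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\hypersetup{colorlinks=true,linkcolor=black}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Exc}{Exc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Uniformly good log minimal models]{Uniformly good minimal models for log canonical 3-folds in characteristic $p>5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

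\begin{abstract}
Let $(X,B)$ be a log canonical $3$-fold pair in characteristic $p>5$ with $K_X+B$ nef and big. We show that $m(K_X+B)$ is Cartier and base point free for an integer $m$ which depends only on the volume and on a DCC set containing the coefficients, and not on $p$. The base point free theorem for $K_X+B+A$ is made uniform in the same way. We also obtain effective birationality, the DCC for volumes and the boundedness of stable $3$-folds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $k$ denotes an algebraically closed field of characteristic $p>5$. The constants in our results depend on neither $k$ nor $p$. We write $I\subset[0,1]\cap\Q$ for a set satisfying the descending chain condition (DCC).

Waldron proved two semi-ampleness theorems for log canonical $3$-fold pairs over $k$ \cite[1.1, 1.2]{Wal}: $K_X+B$ is semi-ample if it is nef and big, and $K_X+B+A$ is semi-ample if it is nef and $A$ is big and semi-ample. The LMMP has since been extended in \cite{HNT,HW}, and work on abundance has removed the bigness assumptions \cite{Xu1,Xu2,BWX,OA1}. These theorems do not say which multiple is base point free. In \cite{Wal} the multiple comes from Keel's theorem \cite{Keel}, and involves an uncontrolled power of $p$.

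We prove that in both of Waldron's theorems it can be chosen uniformly.

\begin{thm}[Uniformly good log minimal models 1]\label{main1}
Fix $I$ and $v>0$. There is a positive integer $m=m(I,v)$ with the following property. Suppose $(X,B)$ is a projective log canonical $3$-fold pair over $k$ with coefficients in $I$, such that $K_X+B$ is nef and $(K_X+B)^3=v$. Then $m(K_X+B)$ is Cartier and base point free. More precisely, it is the pullback of a very ample divisor on the log canonical model.
\end{thm}

\begin{thm}[Uniformly good log minimal models 2]\label{main2}
Fix $I$, $v>0$ and a positive integer $r$. There is a positive integer $m=m(I,v,r)$ with the following property. Suppose $(X,B)$ is a projective log canonical $3$-fold pair over $k$ with coefficients in $I$, and $A$ is a big $\Q$-divisor with $rA$ Cartier and base point free. If $K_X+B+A$ is nef and $(K_X+B+2A)^3=v$, then $m(K_X+B+A)$ is Cartier and base point free.
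\end{thm}

No bound on the Cartier index is assumed: it is part of the conclusion. The dependence on $v$ cannot be dropped, and an upper bound on the volume is not enough (Remark \ref{sharp}).

In characteristic zero, Theorem \ref{main1} is due to Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX1,HMX2,HMX3}. For surfaces it is due to Alexeev \cite{Ale} and, with varying characteristic, to Hacon and Kov\'acs \cite{HK}. The proof in characteristic zero uses Nadel vanishing, subadjunction, generic smoothness and invariance of plurigenera, which are not available to us. Our substitute for the first three is the next theorem.

\begin{thm}\label{seshadri}
There is $\eps_0=\eps_0(I)>0$ with the following property. If $(X,B)$ is a projective log canonical $3$-fold pair over $k$ with coefficients in $I$ and $K_X+B$ is ample, then the Seshadri constant of $K_X+B$ at a general point is at least $\eps_0$.
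\end{thm}

To prove it, we rescale $K_X+B$ until its Seshadri constant lies between $6$ and $7$. At this scale its Frobenius pushforwards are generically globally generated, and determinants of their sections can be used to isolate loci of high multiplicity. If the rescaled volume is large, these loci are the fibres of a fibration. Fibrations in curves, including the wild ones, are treated with the connectedness theorem. Fibrations in surfaces lead to a birationally bounded family of surfaces over imperfect fields.

The same arguments give the other main results of \cite{HMX2,HMX3} on pairs of log general type, in dimension three.

\begin{cor}[Effective birationality]\label{birational}
There is $m_0=m_0(I)$ such that $|\lfloor m(K_X+B)\rfloor|$ defines a birational map whenever $m\geq m_0$ and $(X,B)$ is a projective log canonical $3$-fold pair over $k$ with coefficients in $I$ and $K_X+B$ big.
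\end{cor}

\begin{cor}[DCC for volumes]\label{dcc}
The volumes $\vol(K_X+B)$ of the pairs in Corollary \ref{birational} form a DCC set.
\end{cor}

\begin{cor}[Boundedness of stable $3$-folds]\label{stable}
Fix $I$ and $v>0$. There is $m>0$ such that $m(K_X+B)$ is Cartier and very ample for every projective semi-log canonical $3$-fold pair $(X,B)$ over $k$ with coefficients in $I$, $K_X+B$ ample and $(K_X+B)^3=v$.
\end{cor}

Effective birationality for smooth minimal $3$-folds in positive characteristic was proved by Zhang \cite{Zha}, and Sato \cite{Sato} used Seshadri constants to study the boundedness of weak Fano $3$-folds. We borrow several ideas from elsewhere. The gap between multiplicity loci comes from \cite{EKL}, and the comparison of ordinary and Frobenius jets from \cite{MS}. Determinants of sections of Frobenius pushforwards are used for a different purpose in \cite{OA2}. The rescaling argument and the reduction to toroidal valuations follow \cite{HMX1}, and the use of ultraproducts follows \cite{HK}.

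Our statements concern $\Q$-boundaries in the absolute setting, and we use the theorems of \cite{Wal} as input. In characteristic zero $m$ can also be bounded in terms of the Cartier index alone in the base point free theorem \cite{Kol93,Fuj}; we do not prove a bound of that kind.

Section \ref{sec-limit} treats birationally bounded sequences. The Frobenius arguments are in Section \ref{sec-frob}, and Theorem \ref{seshadri} is proved in Section \ref{sec-sesh}. Theorems \ref{main1} and \ref{main2} follow in Section \ref{sec-main}, and the corollaries in Section \ref{sec-cor}.

\section{Preliminaries}

We may assume that $1\in I$, and we let $b$ be the least positive element of $I$. \emph{Free} means base point free. We write $D\preceq D'$ if $D'-D$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. Pullbacks are often omitted from the notation.

\subsection{3-fold LMMP}

\begin{prop}\label{mmp}
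Let $(X,B)$ be a projective log canonical $3$-fold pair over $k$ with $\R$-boundary.
\begin{enumerate}
\item If $A$ is a semi-ample $\R$-divisor, then $(X,B+A')$ is log canonical for some $0\leq A'\sim_\R A$ \cite{Tan1}.
\item Over any projective base there is a $(K_X+B)$-MMP ending with a log minimal model or a Mori fibre space \cite[1.1]{HNT}. If $K_X+B$ is big over the base, the log minimal model is good \cite[1.1]{Wal}.
\item The cone theorem holds, and each negative extremal ray contains a curve $C$ with $(K_X+B)\cdot C\geq-6$ \cite[1.7]{Wal}.
\item If $X$ is $\Q$-factorial and klt and $K_X+B$ is nef, then $B$ is a convex combination of $\Q$-boundaries $B'$ with $(X,B')$ log canonical and $K_X+B'$ nef \cite[3.8]{BW}.
\item If $B$ is rational and $K_X+B$ is nef, then $K_X+B\succeq0$ \cite[4.4]{Xu1}. If moreover its numerical dimension is $2$, it is semi-ample \cite[1.1]{Xu2}.
\end{enumerate}
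\end{prop}

Applying (1) to $2A$ and halving, we can also preserve the dlt condition. In characteristic zero these statements hold, together with log abundance \cite{KMM}. For surfaces over any field, the LMMP and log abundance hold with $\R$-boundaries \cite{Tan2,Tan3}. Statement (1) holds for surfaces over an $F$-finite field containing an infinite perfect field \cite{Tan1}.

\begin{prop}[{\cite[2.15]{NT}}]\label{connected}
Let $\pi:X\to Z$ be a birational morphism of normal projective $3$-folds over $k$. Let $\Delta$ be a $\Q$-divisor such that $\pi_*\Delta\geq0$ and $-(K_X+\Delta)$ is $\Q$-Cartier and $\pi$-nef. Then the non-klt locus of $(X,\Delta)$ meets each fibre of $\pi$ in a connected set.
\end{prop}

\subsection{Triples}

\begin{defn}
A \emph{triple} $(X,B,A)$ consists of a smooth projective $3$-fold $X$ over $k$, an snc boundary $B$ with coefficients in $I$, and a finite sum $A=\sum_{j\geq1}a_jA_j$ with $a_j\in I\setminus\{0\}$ and $A_j$ effective, free and Cartier, such that $K_X+B+A$ is big.
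\end{defn}

To \emph{blow up} a triple is to pass to a log resolution, pull back $A$, and replace $B$ by its birational transform plus the reduced exceptional divisor. This does not change the sections of multiples of $K_X+B+A$.

By Proposition \ref{mmp}, after blowing up there is a birational morphism $\pi:X\to Z$ to the ample model, with
$$K_X+B+A=\pi^*L+N.$$
Here $L$ is an ample $\Q$-divisor and $N\geq0$ is $\pi$-exceptional. We may assume that $\Exc(\pi)\cup\Supp B$ is an snc divisor. Raising the coefficient of every $\pi$-exceptional divisor to $1$ changes neither $Z$ nor $L$. When this has been done we call the triple \emph{prepared}, and we use the notation $\pi,Z,L,N$. A blow-up of a prepared triple is prepared.

The negativity lemma gives the following, for $D$ nef on $X$ and $G$ $\Q$-Cartier on $Z$:
\begin{equation}\label{neg}
\pi_*D\preceq G\quad\Longrightarrow\quad D\preceq\pi^*G.
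\end{equation}

\begin{lem}\label{relative}
Let $(X,B,A)$ be a triple, $X\to V$ a morphism to a projective variety, and $H$ an ample Cartier divisor on $V$. After blowing up, there is a birational morphism $X\to Z'$ over $V$ such that
$$K_X+B+A+7H=L'+N',$$
where $L'$ is ample on $Z'$, $L'-H$ is nef, and $N'\geq0$ is exceptional over $Z'$.
\end{lem}
\begin{proof}
Take a good log minimal model over $V$, and let $Z'$ be its relative ample model. No negative extremal ray on the minimal model is contracted over $V$. By Proposition \ref{mmp}(3), the log divisor becomes nef after adding $6H$. On $Z'$ it is also ample over $V$, so it becomes ample after adding $7H$.
\end{proof}

\subsection{Seshadri constants and Frobenius}\label{sub-frob}

Let $P$ be an ample $\Q$-divisor on a normal projective $3$-fold $Z$ over $k$. For a smooth point $y$ put
$$\eps(P;y)=\inf_{C\ni y}\frac{P\cdot C}{\mult_yC},\qquad \eps(P)=\sup_y\eps(P;y).$$
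Since ampleness is an open condition, $\eps(P)>s$ implies that $\eps(P;y)>s$ on a dense open set. In particular $\eps(P)$ is unchanged by enlarging $k$.

The letter $q$ always denotes a power $p^e$. We call $P$ \emph{$p$-integral} if some $qP$ is Cartier. For any ample $\Q$-divisor $L$, the numbers $t$ for which $tL$ is $p$-integral are dense in $\R_{>0}$.

Let $P$ be $p$-integral and $s$ a positive integer. By Serre vanishing on the blow-up, if $\eps(P;y)>s$ then $H^0(Z,qP)$ surjects onto $\OO_Z(qP)/\mm_y^{sq}$ for $q\gg0$. If the Seshadri constant exceeds $2s$ at two points, the same holds at both points simultaneously. We combine this with
\begin{equation}\label{powers}
\mm_y^{(j+2)q}\subset(\mm_y^j)^{[q]}\qquad(j\geq1).
\end{equation}

Put $\EE_q(P)=F^e_*\OO_Z(qP)$. On the smooth locus this is locally free of rank $q^3$, with fibre $\OO_Z(qP)/\mm_y^{[q]}$ at $y$. So it is globally generated at $y$ if $\eps(P;y)>3$ and $q\gg0$. Its determinant is given by
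\begin{equation}\label{det}
\frac1{q^3}\,c_1(\EE_q(P))\sim_\Q P+\frac{q-1}{2q}K_Z.
\end{equation}
Indeed, filter $F^{e*}\EE_q(P)$ by the powers of the ideal of the diagonal. The associated graded sheaf is $\OO_Z(qP)$ tensored with the quotient of $\operatorname{Sym}\Omega_Z$ by $q$-th powers. That quotient has determinant $\frac12q^3(q-1)K_Z$.

\subsection{Ultraproducts}

Fix a non-principal ultrafilter on $\mathbb N$. The words \emph{almost all} and the symbol $\lim$ refer to it. If a bounded sequence $x_i$ lies in a DCC set, then
\begin{equation}\label{below}
x_i\leq\lim x_i\quad\text{for almost all }i,
\end{equation}
since otherwise it would have a strictly decreasing subsequence.

Let $k_i$ be fields of characteristics $p_i>5$. We assume that either all are algebraically closed, or each is the separable closure of the function field of a curve over an algebraically closed field. Their ultraproduct $k_\infty$ is separably closed. Either it is algebraically closed, of characteristic $0$ or $p>5$, or it satisfies $[k_\infty:k_\infty^p]=p$.

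A finite diagram of schemes of finite type, sheaves and divisors over $k_\infty$ is defined over a finitely generated subring $R$. There are homomorphisms $R\to k_i$ for almost all $i$, and base change gives objects $Y_i$ over $k_i$, which we call the \emph{members} of $Y$. A non-zero element of $R$ has non-zero image for almost all $i$. Hence a constructible property holds over $k_\infty$ if and only if it holds for almost all members. Intersection numbers, ampleness and freeness pass to almost all members. Conversely, geometrically integral subvarieties of bounded degree in a fixed projective space have finitely many Hilbert polynomials, so they are the members of a variety over $k_\infty$.

Regularity also passes to almost all members. Over perfect fields it is smoothness. In the imperfect case choose a $p$-basis $u_i$ of $k_i$. Then $u=(u_i)$ is a $p$-basis of $k_\infty$ and $\partial_u=(\partial_{u_i})$. By Zariski's Jacobian criterion, a scheme $V(f_1,\dots,f_s)$ of pure codimension $c$ in affine space is regular if and only if the matrix $(\partial f_l/\partial x_j,\ \partial_uf_l)$ has rank $c$ at each of its points. This condition passes to the members. Applying it to the strata, we see that the members of an snc pair are snc, with the same dual complex.

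\section{Birationally bounded sequences}\label{sec-limit}

In this section $n\in\{2,3\}$, and the fields $k_i$ are algebraically closed if $n=3$. For $n=2$ we define triples and their blow-ups as before, with $X$ a regular, geometrically integral, projective surface.

\begin{lem}\label{transfer}
Let $Y$ be a regular, geometrically integral, projective $n$-fold over $k_\infty$. Let $G=K_Y+\Delta+A$, with $\Delta$ an snc $\R$-boundary and $A$ a semi-ample $\R$-divisor. Suppose that almost all members $G_i$ are big. Then $G$ is big, and $\vol(G_i)=\vol(G)$ for almost all $i$. Moreover, for each $\R$-divisor $E$ there is a constant $c$ such that, for almost all $i$,
$$\vol(G_i-\delta E_i)\geq\vol(G)-c\delta\qquad\text{for all }\delta>0.$$
\end{lem}
\begin{proof}
Replace $A$ so that $(Y,\Delta+A)$ is dlt, and run the MMP. If it ended with a Mori fibre space, then on a higher model $G$ would have negative intersection with a product of $n-1$ free divisors. The same would hold for $G_i$, which is impossible. So we reach a log minimal model $Y'$. On a common resolution $G=G'+N$, where $G'$ is nef on $Y'$ and $N\geq0$ is exceptional over $Y'$.

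We claim that almost all $G_i'$ are nef. For $n=2$, or in characteristic zero, $G'$ is semi-ample and this is clear. Otherwise we may assume that the boundary is rational, by Proposition \ref{mmp}(4). If the numerical dimension is at least $2$, then $G'$ is again semi-ample. If it is at most $1$, then $G'$ is $\Q$-linearly equivalent to an effective divisor on whose components $G'$ is numerically trivial. This property passes to the members and implies nefness.

Thus $\vol(G_i)=G'^n=\vol(G)$. Choose $H$ ample with $H-E$ effective. Siu's inequality gives $\vol(G_i-\delta E_i)\geq G'^n-n\delta\,G'^{n-1}\cdot H$.
\end{proof}

\begin{prop}\label{limit}
Let $(X_i,B_i,A_i=\sum_{j\geq1}a_{ij}A_{ij})$ be triples of dimension $n$ over $k_i$, and put $D_i=K_{X_i}+B_i+A_i$. Suppose there are free divisors $A_{i0}$ defining birational morphisms such that, for $H_i=\sum_{j\geq0}A_{ij}$, the numbers $H_i^n$ and $B_i\cdot H_i^{n-1}$ are bounded.

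Then there is a regular projective variety $Y$ over $k_\infty$ with a big divisor $G=K_Y+\Delta+\sum a_jA_{Y,j}$, where $\Delta$ is an snc $\R$-boundary, the $A_{Y,j}$ are free and $a_j=\lim a_{ij}$, such that the following hold for almost all $i$.
\begin{enumerate}
\item After blowing up $X_i$ there is a birational morphism $\mu_i:X_i\to Y_i$, and the $A_{ij}$ are linearly equivalent to the pullbacks of the members of the $A_{Y,j}$.
\item $H^0(X_i,mD_i)\subset H^0(Y_i,\lfloor mG_i\rfloor)$ for sufficiently divisible $m$.
\item $\vol(D_i)\leq\vol(G)=\lim\vol(D_i)$.
\end{enumerate}
In particular $\lim\vol(D_i)>0$.
\end{prop}

\begin{proof}
\textbf{Step 1}: A common model.

Discard the trivial $A_{ij}$. The number of those remaining is at most $H_i^n$, so we may take it to be constant. Also $h^0(A_{ij})\leq h^0(H_i)\leq H_i^n+n$. Hence the product of the morphisms given by the $A_{ij}$ maps $X_i$ birationally onto a variety $Y_i'$ of bounded degree in a fixed product of projective spaces. The pushforward of $\Supp B_i$ has bounded degree, so it lies in a hypersurface section of $Y_i'$ of bounded degree.

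These data are the members of a variety $Y'$ and a hypersurface section over $k_\infty$. Take a projective log resolution $Y^0\to Y'$, with a reduced snc divisor $\Sigma^0$ whose complement maps isomorphically onto an open set missing the hypersurface. Blow up $X_i$ so that it dominates $Y^0_i$. The pushforward of $B_i$ to $Y^0_i$ is then supported in $\Sigma^0_i$. We choose the canonical divisors compatibly, and take the $A_{ij}$ to be the pullbacks of the members of effective free divisors $A_{Y,j}$ on $Y^0$. Put $A_Y=\sum a_jA_{Y,j}$. By \eqref{below}, $a_{ij}\leq a_j$ for almost all $i$.

\textbf{Step 2}: The limit boundary.

Each stratum of $\Sigma^0$ of codimension $c$ gives a cone $\sigma=\R^c_{\geq0}$. The primitive vectors $w$ of the resulting cone complex correspond to the divisors $E_w$ of log discrepancy zero over $(Y^0_i,\Sigma^0_i)$. We call these divisors \emph{toroidal}. Every other divisor has log discrepancy at least $1$.

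If $E_w$ appears on $X_i$, let $\alpha_i(w)$ be $1$ minus its coefficient in $B_i$. Otherwise put $\alpha_i(w)=0$. Blowing up does not change these numbers. Let $\alpha(w)=\lim\alpha_i(w)$. By \eqref{below}, for each $w$ we have $\alpha_i(w)\geq\alpha(w)$ for almost all $i$.

The coordinates of the points $w/\alpha(w)$ with $\alpha(w)>0$ lie in a DCC set, because the closure of $I$ satisfies the DCC. By Dickson's lemma, in each cone finitely many of these points are minimal for the coordinatewise order, and every other one lies above one of them. Let $\mathcal V$ be the finite set of vectors $w$ giving the minimal points. For $x\in\sigma$ define
$$\psi(x)=\max\Big\{\sum_{w\in\mathcal V\cap\sigma}\lambda_w\alpha(w)\ :\ \lambda_w\geq0,\ \sum\lambda_ww\leq x\Big\}.$$
These functions agree on common faces. By the choice of $\mathcal V$, we have $\psi(w)\geq\alpha(w)$ for every primitive $w$.

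By linear programming, $\sigma$ is covered by cones on which $\psi$ is linear, each spanned by elements of $\mathcal V$ and coordinate vectors. These cones are rational. So there is a sequence of blow-ups of strata $(Y,\Sigma)\to(Y^0,\Sigma^0)$ such that $\psi$ is linear on each cone of $(Y,\Sigma)$. Put
$$\Delta=\sum_{E_w\subset\Sigma}\big(1-\min\{\psi(w),1\}\big)E_w,\qquad G=K_Y+\Delta+A_Y.$$
Blow up $X_i$ so that it dominates $Y_i$. This gives (1).

\textbf{Step 3}: The upper bound.

Take $i$ such that $a_{ij}\leq a_j$ for all $j$ and $\alpha_i\geq\alpha$ on $\mathcal V$. A non-zero section of $mD_i$ is also a section of $m(K_{Y^0_i}+\Sigma^0_i+A_i)$. Near the generic point of the stratum of $\sigma$, write it as a regular function $g$ times a local generator. For $x\in\sigma$ let $m\phi(x)$ be the value on $g$ of the monomial valuation with weights $x$.

The function $\phi$ is a minimum of non-negative linear functions, so it is monotone and superadditive. Since we started with a section of $mD_i$, we have $\phi(w)\geq\alpha_i(w)\geq\alpha(w)$ for $w\in\mathcal V$. Hence $\phi\geq\psi$. This is the condition needed along $\Sigma_i$ for the section to lie in $H^0(Y_i,\lfloor mG_i\rfloor)$, and away from $\Sigma_i$ there is no boundary. So (2) holds. By Lemma \ref{transfer}, $G$ is big and $\vol(D_i)\leq\vol(G)$ for almost all $i$.

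\textbf{Step 4}: The lower bound.

Fix $\delta>0$. We claim that for almost all $i$
\begin{equation}\label{lower}
\mu_i^*(K_{Y_i}+\Delta_i-\delta\Sigma_i)\leq K_{X_i}+B_i.
\end{equation}
This holds along non-toroidal divisors, since their log discrepancy is at least $1$. Write a primitive vector as $w=\sum n_lw_l$, where the $w_l$ span a cone of $(Y,\Sigma)$ and the $n_l$ are positive integers. The log discrepancy of $E_w$ for $(Y_i,\Delta_i-\delta\Sigma_i)$ is
$$\sum_l n_l\big(\min\{\psi(w_l),1\}+\delta\big)\ \geq\ \min\{\psi(w),1\}+\delta\sum_l n_l\ \geq\ \alpha(w)+\delta\sum_l n_l.$$
We need this to be at least $\alpha_i(w)$. That is automatic if $\delta\sum n_l\geq1$. Only finitely many $w$ remain, and for these it holds for almost all $i$. This proves \eqref{lower}.

It follows that $D_i\geq\mu_i^*(G-\delta(\Sigma+A_Y))_i$ for almost all $i$. Lemma \ref{transfer} now gives $\lim\vol(D_i)\geq\vol(G)-c\delta$. Letting $\delta\to0$ proves (3).
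\end{proof}

\section{Linear systems from Frobenius}\label{sec-frob}

\subsection{Isolating loci of high multiplicity}

For a positive integer $M$, put $M^\dagger=(24M+12)^3$.

\begin{prop}\label{isolate}
Let $P$ be a $p$-integral ample $\Q$-divisor on a normal projective $3$-fold $Z$ over $k$, with $P-K_Z\sim_\Q\Delta\geq0$. Let $y\notin\Supp\Delta$ be a smooth point with $\eps(P;y)>3$. Suppose that $0\leq D\sim_\Q P$ and $\mult_yD\geq M^\dagger$.

Then there are a subvariety $W$ with $y\in W\subset\Supp D$, an integer $r>0$ and a linear subsystem of $|rP|$, such that $W$ is an irreducible component of the base locus and every member has multiplicity greater than $rM$ along $W$.
\end{prop}

\begin{proof}
Put $j=6M+1$ and $a=4(j+2)$, so that $M^\dagger=a^3$. For $0\leq l\leq3$, let $Z_l$ be the set of smooth points where $D$ has multiplicity at least $a^l$. Choose irreducible components $W_l$ of $Z_l$ with
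$$y\in W_3\subset W_2\subset W_1\subset W_0.$$
They have dimension at most $2$, so $W_l=W_{l+1}$ for some $l$. Let $W$ be the closure of this set and put $D'=D/(2a^l)$. Then $D'$ has multiplicity at least $a/2$ along $W$, and less than $1/2$ at smooth points outside $Z_l$.

For $q\gg0$ choose $\lambda\in[q/2,q]$ with $\lambda D'$ Cartier. The Cartier divisor $qP-\lambda D'$ is numerically a multiple of $P$ with coefficient at least $q/2$, so it is free by Fujita vanishing. Hence there is $s\in H^0(Z,qP)$ whose divisor equals $\lambda D'$ near $y$. Choose a smooth neighbourhood $U$ of $y$, disjoint from $\Supp\Delta$, on which this equality holds and on which $\EE_q(P)$ and $\EE_q(2P)$ are globally generated.

Let $z\in U\setminus Z_l$, so that $\mult_zs\leq q/2$. In general local coordinates, $\OO_{Z,z}/(s,x_2^q,x_3^q)$ has length $q^2\mult_zs\leq q^3/2$. Therefore $s\cdot H^0(Z,qP)$ spans a subspace of dimension at least $q^3/2$ in the fibre of $\EE_q(2P)$ at $z$. Choose $q^3$ global sections which form a basis of this fibre, at least half of them divisible by $s$.

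At a point $w\in W\cap U$ we have $\mult_ws\geq(j+2)q$. By \eqref{powers}, the sections divisible by $s$ lie in $\mm_w^j\EE_q(2P)$. So the wedge product of the chosen sections vanishes to order at least $jq^3/2$ at $w$, and does not vanish at $z$.

Divide its divisor by $q^3$, and add $\frac{q-1}{2q}\Delta$ and a general effective $\Q$-divisor in the class $\frac{q+1}{2q}P$. By \eqref{det} the result is an effective divisor $\Theta_z\sim_\Q3P$. It misses $z$ and has multiplicity at least $j/2>3M$ along $W$.

By Noetherianity, finitely many $\Theta_z$ have no common point in $U\setminus Z_l$. Take the linear system spanned by the corresponding divisors $\frac r3\Theta_z$, for $r$ sufficiently divisible. On $U$ its base locus contains $W$ and lies in $Z_l$, so $W$ is a component.
\end{proof}

\subsection{Birational maps of bounded degree}

\begin{prop}\label{bounded}
Let $(X,B,A)$ be a prepared triple. Let $t\geq1$ be such that $P=tL$ is $p$-integral and $\eps(P)>6$.
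\begin{enumerate}
\item $\pi_*(B+A)\preceq4P$.
\item If $G$ is an integral divisor on $X$ and $G-K_X-P$ is big, then $|G|$ defines a birational map.
\item There is $c=c(I)$ with the following property. After blowing up, there is a free divisor $A_0$ defining a birational morphism such that $H=\sum_{j\geq0}A_j$ satisfies
$$H^3+B\cdot H^2\leq cP^3.$$
Suppose also that $f:X\to T$ is a contraction onto a curve, with general fibre $S$, and that some $A_j$ is the pullback of an ample divisor on $T$. Then
$$H^2\cdot S+B\cdot H\cdot S\leq cP^2\cdot S.$$
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $q\gg0$ the sheaf $\EE_q(P)$ is generically globally generated. By \eqref{det}, $K_Z+3P\succeq0$. Hence $\pi_*(B+A)=L-K_Z\preceq4P$.

(2) We argue as in \cite{MS}. There is a dense open set on which $K_X+q(G-K_X-P)$ is free for $q\gg0$. Shrink it so that $\pi$ is an isomorphism on it and the Seshadri constants of $P$ there exceed $6$. Let $x,y$ be distinct points of this set. By Subsection \ref{sub-frob}, for $q\gg0$ the sections of $K_X+q(G-K_X)$ generate this line bundle modulo $(\mm_x\mm_y)^{[q]}$ as a vector space, and likewise modulo $(\mm_x^2)^{[q]}$. The trace map
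$$F^e_*\OO_X(K_X+q(G-K_X))\to\OO_X(G)$$
is surjective because $X$ is smooth. So $|G|$ separates points and tangent vectors on the open set.

(3) Put $u=\lfloor t\rfloor+1\leq2t$ and
$$G=(u+1)K_X+\lceil uB\rceil+\sum_{j\geq1}\lceil ua_j\rceil A_j.$$
Then $G-K_X-P\geq(u-t)L$, so $|G|$ is birational by (2). Blow up so that its movable part $A_0$ is free. Since
$$G+\sum_{j\geq1}A_j\leq(u+1)(K_X+B+A)+\tfrac2b(B+A),$$
part (1) and \eqref{neg} give $H\preceq c_1P$ with $c_1=3+8/b$.

Apply Lemma \ref{relative} to the product of the morphisms given by the $A_j$, $j\geq0$. We get $K_X+B+A+7H=L'+N'$ with $N'\cdot H^2=0$. By \eqref{neg}, $L'\preceq c_2P$ with $c_2=1+7c_1$.

A general complete intersection of two members of $|H|$ is an integral curve, so $(K_X+2H)\cdot H^2\geq-2$. Therefore
$$H^3+B\cdot H^2\leq H^3+L'\cdot H^2-K_X\cdot H^2\leq L'\cdot H^2+5H^3\leq6c_2^3P^3.$$
In the fibred case $S$ is integral and is pulled back from $Z'$. So $N'\cdot H\cdot S=0$ and $(K_X+H)\cdot H\cdot S\geq-2$, and the same computation applies on $S$.
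\end{proof}

Here and below we use that the generic fibre of a contraction from a smooth variety over $k$ onto a curve is geometrically integral.

\section{Seshadri constants}\label{sec-sesh}

In this section we assume, as we may, that $k$ is uncountable. A \emph{very general} point is one outside a suitable countable union of proper closed subsets. Let $(X,B,A)$ be a prepared triple, $P=tL$ with $t>0$ rational, and $M>7$ an integer.

\begin{defn}
A curve $C\not\subset\Exc(\pi)$ is an \emph{$M$-curve} if, for some $r>0$, it is an irreducible component of the base locus of a linear system $\Lambda_C\subset|rP|$ whose members have multiplicity at least $rM$ along $C$. A prime divisor $W\subset X$ is an \emph{$M$-surface} if $P-MW$ is big.
\end{defn}

\begin{lem}\label{two}
If a very general point $y$ lies on two distinct $M$-surfaces, then it lies on an $M$-curve.
\end{lem}
\begin{proof}
There are countably many numerical classes $P-MW$. We may therefore assume that $y$ avoids the augmented base locus of each one that is big. Let $W$ and $W'$ be the two surfaces. For $r$ sufficiently divisible, the span of
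$$rMW+|r(P-MW)|\quad\text{and}\quad rMW'+|r(P-MW')|$$
has base locus $W\cap W'$ near $y$. Any component of $W\cap W'$ through $y$ is an $M$-curve.
\end{proof}

\begin{lem}\label{fibration}
Let $T$ be a locally closed subvariety of the Hilbert scheme of $X$ parametrising integral subvarieties. Suppose that a dense set of points of $X$ each lie on exactly one of them. Then after blowing up there is a contraction $f:X\to Y$ whose general fibres are supported on the birational transforms of general members of the family.
\end{lem}
\begin{proof}
The universal family is generically finite and purely inseparable over $X$. So $k(T)^q\subset k(X)$ for some $q$. Resolve the resulting rational map and take its Stein factorisation.
\end{proof}

\subsection{Fibrations in curves}

\begin{prop}\label{curves}
There are $M_0$ and $t_0$, depending only on $I$, with the following property. If $t\geq t_0$ and $\eps(P)<7$, then no $M_0$-curve passes through a very general point.
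\end{prop}

\begin{proof}
Consider the numbers obtained by adding finitely many elements of $I$, with repetition, to an integer which is at least $-2$. They form a DCC set. Let $\delta$ be its least positive element. Choose $M=M_0\geq60(1+2/\delta)$ and $t_0=14/\delta$. Suppose that the $M$-curves are not contained in a countable union of proper closed subsets.

\textbf{Step 1}: The $M$-curves form a fibration.

Let $C$ be an $M$-curve. Let $w\in C$ be a smooth point of $C$ outside $\Exc(\pi)$ and outside the other components of the base locus of $\Lambda_C$. Any curve $C'$ with $P\cdot C'<7\mult_wC'$ lies in that base locus, so it equals $C$. Such a curve exists because $\eps(P)<7$. Hence
$$P\cdot C<7,$$
and no other $M$-curve passes through $w$.

For fixed $r$, being an $M$-curve is a constructible condition on the Hilbert scheme. So there is an irreducible family of $M$-curves, all with the same $r$, which dominates $X$. By Lemma \ref{fibration} we may assume that there is a contraction $f:X\to Y$ onto a surface whose general reduced fibre $C$ is an $M$-curve.

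The generic fibre of $f$ is a regular curve whose global functions are $k(Y)$, so its canonical divisor has degree at least $-2$. The general fibre is a positive multiple of $C$ as a cycle. Thus $K_X\cdot C\geq-2$. The number $d=(K_X+B+A)\cdot C=(L+N)\cdot C$ is positive, so
\begin{equation}\label{gap}
d\geq\delta,\qquad B\cdot C\leq d+2.
\end{equation}

\textbf{Step 2}: Multiplicities on an exceptional divisor.

Let $E$ be a $\pi$-exceptional prime divisor which dominates $Y$. Let $z\in E$ be a general point and $C$ the reduced fibre through $z$. We claim that
\begin{equation}\label{small}
\mult_R\Lambda_C\leq7r\quad\text{for every curve $R$ with }z\in R\subset E.
\end{equation}
Suppose this fails for some $R$. As $E\to Y$ is quasi-finite at $z$, the image $f(R)$ is a curve. The reduced fibres over points of $f(R)$ near $f(z)$ are $M$-curves meeting $R$. They have $P$-degree less than $7$, so they lie in the base locus of $\Lambda_C$. They sweep out a surface containing $C$, which contradicts the definition of an $M$-curve.

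In particular $\mult_E\Lambda_C\leq7r$. So there are only finitely many curves in $E$ along which $\Lambda_C$ has multiplicity greater than $7r$.

\textbf{Step 3}: The coefficient $a$ of $E$ in $N$ is at most $30/M$.

We choose distinct general points $z,z'\in E$ with $\pi(z)=\pi(z')$, lying on reduced fibres $C$ and $C'$. Near $z$, both $\Exc(\pi)$ and $\Supp B$ equal $E$. We can arrange that every $\pi$-contracted curve $R$ through $z$ satisfies
$$\mult_R\Lambda_C\leq7r\quad\text{and}\quad\mult_R\Lambda_{C'}\leq7r.$$
The first inequality is \eqref{small}. If $\pi(E)$ is a point, the second is obtained by choosing $z'$ first and then $z$ outside the finitely many curves found in Step 2. If $\pi(E)$ is a curve, take $z$ and $z'$ on the same component of a general fibre of $E\to\pi(E)$. That component is the only possible $R$, and \eqref{small} applies at $z'$ as well.

Let $D_1,\dots,D_s$ be general members of $\Lambda_C$ and put
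$$\Gamma=\frac2{rMs}\sum_l D_l.$$
Then $\mult_C\Gamma\geq2$. Any $\dim\Lambda_C+1$ of the $D_l$ span $\Lambda_C$. So along any curve, at most $\dim\Lambda_C$ of them have larger multiplicity than $\Lambda_C$ does, and their multiplicities are bounded independently of $s$ and of the curve. Hence for $s\gg0$ we have $\mult_R\Gamma\leq15/M$ for all $R$ as above. Define $\Gamma'$ in the same way from $\Lambda_{C'}$.

Put $\Delta=B-N+\Gamma+\Gamma'$. Then $\pi_*\Delta\geq0$, and
$$-(K_X+\Delta)\sim_\Q A-L-\tfrac4MP$$
is $\pi$-nef. The non-klt locus of $(X,\Delta)$ contains $C$ and $C'$, and hence $z$ and $z'$. By Proposition \ref{connected} it contains a $\pi$-contracted curve $R$ through $z$.

At the generic point of $R$ we have $\Delta=(1-a)E+\Gamma+\Gamma'$. An effective divisor of multiplicity less than $1$ on a smooth variety is klt. Therefore $\max\{1-a,0\}+30/M\geq1$, which gives $a\leq30/M$.

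\textbf{Step 4}: Conclusion.

A general $C$ meets only those components of $N$ which dominate $Y$, and these have coefficient $1$ in $B$. By Step 3 and \eqref{gap},
$$N\cdot C\leq\frac{30}M(d+2)\leq\frac d2.$$
So $P\cdot C=t(d-N\cdot C)\geq t_0\delta/2=7$. This contradicts Step 1.
\end{proof}

\subsection{The lower bound}

Theorem \ref{seshadri} follows by applying the next result to a log resolution, with $A=0$.

\begin{thm}\label{seshadri-triples}
There is $\eps_0=\eps_0(I)>0$ such that $\eps(L)>\eps_0$ for every prepared triple.
\end{thm}

\begin{proof}
Suppose there is a sequence of prepared triples along which $\eps(L)\to0$. We omit the index and pass to subsequences freely. Choose $t$ such that $P=tL$ is $p$-integral and $6<\eps(P)<7$. Then $t\to\infty$. Note that $P-K_Z=(t-1)L+\pi_*(B+A)\succeq0$.

\textbf{Step 1}: The volume of $P$ is unbounded.

If $P^3$ were bounded, Proposition \ref{bounded}(3) would allow us to apply Proposition \ref{limit}. But $\vol(K_X+B+A)=P^3/t^3$ would tend to $0$, a contradiction. So we may assume that $P^3\to\infty$.

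\textbf{Step 2}: A fibration in surfaces.

Choose integers $M\geq M_0$ tending to infinity with $P^3>(M^\dagger)^3$. For a very general point $y$, counting sections gives $0\leq D\sim_\Q P$ with $\mult_yD\geq M^\dagger$. Let $W\ni y$ be given by Proposition \ref{isolate}.

It is not a point, because some curve through $y$ has $P\cdot C<7\mult_yC$ and so lies in the base locus. It is not a curve, by Proposition \ref{curves}. So its birational transform is an $M$-surface. By Lemma \ref{two} and Proposition \ref{curves}, this is the only $M$-surface through $y$.

Being an $M$-surface is a numerical condition, so some irreducible family of $M$-surfaces dominates $X$. By Lemma \ref{fibration}, after blowing up there is a contraction $f:X\to T$ onto a curve such that $P-MS$ is big for a general fibre $S$.

\textbf{Step 3}: Adding fibres.

Apply Lemma \ref{relative} to $f$ and a point of $T$. We get $K_X+B+A+7S=L'+N'$, with $L'$ ample on $Z'$ and $L'-S$ nef. By \eqref{neg}, $L'\preceq(1/t+7/M)P$. Comparing degrees on curves through a general point gives
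$$\eps(L')<\eta:=7(1/t+7/M),$$
and $\eta\to0$.

Assume that $\eta<1$. Through any smooth point $z$ of $Z'$ there is a curve $C$ with
$$S\cdot C\leq L'\cdot C<\eta\mult_zC.$$
Such a curve must lie in the fibre through $z$, so $S\cdot C=0$. Hence $L_h=L'+(h-7)S$ satisfies $\eps(L_h)\leq\eta$ for all $h\geq7$.

For large integers $h$ the divisor $hS$ is free. So $(X,B,A+hS)$ is a triple, with ample model $(Z',L_h)$. We prepare these triples, which can be done independently of $h$.

The numbers $\eps(L_h)$ are non-decreasing in $h$. So there are $t'$ and $h_0$ such that, for all $h\geq h_0$, the divisor $hS$ is free, $P_h=t'L_h$ is $p$-integral and $6<\eps(P_h)<7$. We have $t'\geq6/\eta\to\infty$. The number $P_h^2\cdot S$ does not depend on $h$.

\textbf{Step 4}: We have $P_h^2\cdot S\leq(M_0^\dagger)^2$.

Suppose not. Let $y$ be a point which is very general for all $h$ at once. Its fibre $S_y$ is integral and $f$ is smooth at $y$. Let $\widehat\OO$ be the completed local ring of $T$ at $f(y)$, and choose a section $\gamma$ of $f$ over $\widehat\OO$ passing through $y$.

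For $r$ large and divisible put $l=rM_0^\dagger$. The free module $f_*\OO_X(rP_{h_0})\otimes\widehat\OO$ has rank greater than $l(l+1)/2$. So its elements vanishing to order $l$ along $\gamma$ form a non-zero saturated submodule. A primitive element of this submodule has multiplicity at least $l$ at $y$, and does not vanish on $S_y$.

For $h\gg0$ this element agrees, modulo the $l$-th power of the maximal ideal of $\widehat\OO$, with a global section of $rP_h$. We obtain $0\leq D\sim_\Q P_h$ with $\mult_yD\geq M_0^\dagger$ and $S_y\not\subset\Supp D$.

As in Step 2, Propositions \ref{isolate} and \ref{curves} give an $M_0$-surface for $P_h$ which passes through $y$ and lies in $\Supp D$. For $h\gg0$ the fibre $S_y$ is a second one. This contradicts Lemma \ref{two} and Proposition \ref{curves}.

\textbf{Step 5}: The generic fibre.

Restrict the triple $(X,B,A+h_0S)$ to the generic fibre of $f$, and extend scalars to the separable closure of $k(T)$. This gives a sequence of triples of dimension $2$. By Step 4 and Proposition \ref{bounded}(3), it satisfies the assumptions of Proposition \ref{limit}. But the volumes are $P_{h_0}^2\cdot S/t'^2$, which tend to $0$. This contradiction completes the proof.
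\end{proof}

\begin{cor}\label{applies}
After blowing up, any sequence of prepared triples with $L^3$ bounded satisfies the assumptions of Proposition \ref{limit}.
\end{cor}
\begin{proof}
Choose $t$ with $1+6/\eps_0\leq t\leq2+6/\eps_0$ and $tL$ $p$-integral, and apply Proposition \ref{bounded}(3).
\end{proof}

\section{Uniformly good log minimal models}\label{sec-main}

\subsection{Big log divisors}

\begin{prop}\label{same}
Let $(X_i,B_i,A_i)$ be prepared triples with $L_i^3=v$ for all $i$. Let $Y$ and $G$ be given by Corollary \ref{applies} and Proposition \ref{limit}, and let $(V,J)$ be the ample model of $G$. Then $J$ is a $\Q$-Cartier $\Q$-divisor, and $(Z_i,L_i)$ is the member $(V_i,J_i)$ for almost all $i$.
\end{prop}
\begin{proof}
The ample model exists because $G$ is big, and a priori $J$ is an ample $\R$-divisor. On a common resolution $W$ of $Y$ and $V$ we have $G=J+N_W$, with $N_W\geq0$ exceptional over $V$. We may assume that $X_i$ dominates $W_i$. We compare divisors on $X_i$, using the representatives chosen in the proof of Proposition \ref{limit}.

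Since $L_i$ is semi-ample, Proposition \ref{limit}(2) gives $L_i\leq G_i=J_i+N_{W,i}$. By the negativity lemma over $V_i$, the divisor $E=J_i-L_i$ is effective. Proposition \ref{limit}(3) gives $J_i^3=v$. So
$$0=J_i^3-L_i^3=E\cdot(J_i^2+J_i\cdot L_i+L_i^2).$$
Each term is non-negative, so $E\cdot L_i^2=0$, and $E$ is exceptional over $Z_i$. But $E$ is nef over $Z_i$, so $E=0$ by the negativity lemma.

Thus $V_i$ and $Z_i$ are ample models of the same divisor, and they coincide. The coefficients of $J$ are those of $L_i$, so they are rational. Finally, an $\R$-Cartier $\Q$-divisor is $\Q$-Cartier.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By \cite[1.1]{Wal}, $K_X+B$ is the pullback of an ample $\Q$-divisor $L$ on the log canonical model $Z$. A log resolution of $(X,B)$ gives a prepared triple with $A=0$ and with ample model $(Z,L)$.

If the theorem fails, there is a sequence of such pairs for which $i!\,L_i$ is not a very ample Cartier divisor. Apply Proposition \ref{same}. Some multiple $mJ$ is Cartier and very ample, and so is $mL_i$ for almost all $i$. For $i\geq m$ this is a contradiction.
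\end{proof}

\subsection{Big boundary divisors}

\begin{proof}[Proof of Theorem \ref{main2}]
Add $1/r$ to $I$. Suppose there is a sequence as in the statement for which $i!\,(K_{X_i}+B_i+A_i)$ is not a free Cartier divisor.

By \cite[1.2]{Wal}, $K_{X_i}+B_i+2A_i$ is the pullback of an ample divisor $L_i$ under a birational contraction $X_i\to Z_i$. Both $K_{X_i}+B_i+A_i$ and $A_i$ are nef, so $A_i$ is trivial on the contracted curves. As $rA_i$ is free, it descends to $Z_i$.

Writing $2A_i=\frac1r(2rA_i)$, we obtain prepared triples on log resolutions. Apply Proposition \ref{same} and keep the notation of its proof. Then $G=K_Y+\Delta+2A$, where $2rA$ is a free divisor whose members give the $2rA_i$. In particular $A$ is big.

A curve on $W$ contracted over $V$ has members contracted over $V_i=Z_i$, so $A$ is trivial on it. Hence $2rA$ descends to a free divisor on $V$, and $J=K_V+\Delta_V+2A$. On $W$ we have
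$$K_Y+\Delta=K_V+\Delta_V+N_W,$$
so $(V,\Delta_V)$ is log canonical.

The divisor $J-A=K_V+\Delta_V+A$ is nef, since a negative curve would have negative members. It is therefore semi-ample, by \cite[1.2]{Wal} or, in characteristic zero, by \cite{KMM}. Choose $m$ divisible by $2r$ such that $m(J-A)$ is Cartier and free. Then $m(L_i-A_i)$ is Cartier and free for almost all $i$, and so is its pullback $m(K_{X_i}+B_i+A_i)$. This is a contradiction.
\end{proof}

\begin{rem}\label{sharp}
An upper bound on the volume does not bound $m$, even for $I=\{1\}$. Take four general lines in $\PP^2$. Let $S\to\PP^2$ be the weighted blow-up, with weights $(1,l)$, of the intersection point of two of them. Let $E$ be the exceptional curve and $B_S$ the birational transform of the four lines.

Then $(S,B_S)$ is log canonical and $K_S+B_S\sim H-E$, where $H$ is the pullback of a line. This is the class of the birational transform of one of the two lines, which has self-intersection $1-1/l$. So it is nef and big for $l\geq2$, and $(K_S+B_S)\cdot E=1/l$. The product with a curve of genus $2$ has volume $6(1-1/l)<6$ and Cartier index at least $l$.
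\end{rem}

\section{Boundedness}\label{sec-cor}

\begin{proof}[Proof of Corollary \ref{birational}]
The sections of $\lfloor m(K_X+B)\rfloor$ are those of $\lfloor mL\rfloor$ on the log canonical model. So we may assume that $(X,B,0)$ is a prepared triple. Choose $P=tL$ as in Corollary \ref{applies}.

The fractional part $\{mB\}$ is supported on the birational transform of $\pi_*B$. By Proposition \ref{bounded}(1), $\{mB\}\preceq\frac4bP$. Hence
$$\lfloor m(K_X+B)\rfloor-K_X-P\succeq\big(m-1-t(1+4/b)\big)L.$$
This is big once $m$ exceeds a constant depending only on $I$. Now apply Proposition \ref{bounded}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{dcc}]
A strictly decreasing sequence of volumes $v_i$ is bounded. By Corollary \ref{applies} and Proposition \ref{limit}(3), it would satisfy $v_i\leq\lim v_i$ for almost all $i$, which is impossible.
\end{proof}

For the last corollary we need Koll\'ar's gluing theorem. Let $(\bar X,\bar D+\bar B)$ be a projective, possibly disconnected, log canonical $3$-fold pair with $\bar D$ reduced and ample log divisor. Let $\tau$ be a generically fixed point free involution of the normalisation of $\bar D$ which preserves the different. Then these data are the normalisation of a semi-log canonical pair with ample log divisor. This is \cite[5.13]{Kol13} in characteristic zero, and is due to Posva \cite{Pos} for $p>5$. A demi-normal variety in characteristic other than $2$ is determined by $(\bar X,\bar D,\tau)$ \cite[5.3]{Kol13}.

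\begin{proof}[Proof of Corollary \ref{stable}]
Suppose there is a sequence for which $i!\,(K_{X_i}+B_i)$ is not a very ample Cartier divisor. Let $(\bar X_i,\bar D_i+\bar B_i,\tau_i)$ be the normalisations, with their conductors and involutions.

By Corollary \ref{dcc}, the volumes of the components lie in a DCC set of positive numbers. They add up to $v$, so there are finitely many possibilities for their number and their values. By Theorem \ref{main1}, a fixed multiple $H_i$ of $K_{\bar X_i}+\bar D_i+\bar B_i$ is Cartier and very ample.

The integer $K_{\bar X_i}\cdot H_i^2$ is at least $-4H_i^3$. So $(\bar D_i+\bar B_i)\cdot H_i^2$ takes finitely many values. By the DCC, the coefficients of $\bar B_i$ lie in a finite set, and the boundaries have bounded degree. Hence almost all of these pairs are the members of a pair $(\bar X,\bar D+\bar B)$ over $k_\infty$ with ample log divisor. Passing to the members of a log resolution shows that it is log canonical.

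Each $\tau_i$ preserves the different, and hence the numerical class of $H_i$. So the graphs of the $\tau_i$ have bounded degree. They are therefore the members of a generically fixed point free involution $\tau$ which preserves the different.

Gluing gives a semi-log canonical pair $(X,B)$ over $k_\infty$ with $m(K_X+B)$ Cartier and very ample for some $m$. Almost all of its members are demi-normal with normalisation data $(\bar X_i,\bar D_i+\bar B_i,\tau_i)$, so they are the pairs $(X_i,B_i)$. Thus $m(K_{X_i}+B_i)$ is Cartier and very ample for almost all $i$, a contradiction.
\end{proof}

\end{document}
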